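\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\begin{center}
{\bf The recurrence of anomalous waves and the exponential growth of Sobolev norms\\ for the periodic hyperbolic NLS equation}
\vskip 10pt
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The hyperbolic cubic Nonlinear Schr\"odinger (NLS) equation governs the envelope of gravity waves on deep water. Its constant background has unstable modes of arbitrarily high frequency, and Martin and Yuen observed numerically in 1980 that energy leaks towards these modes in a nearly recurrent way. We use this mechanism to answer, for this equation, Bourgain's question of how fast the Sobolev norms of a periodic solution can grow. On every rectangular two-torus with irrational aspect ratio we construct global solutions of bounded amplitude, starting arbitrarily close to a constant, such that i) the solution follows an infinite sequence of Akhmediev breathers whose frequencies tend to infinity; ii) it returns to the background between consecutive breathers; iii) its Sobolev norms grow exponentially along a sequence of times. The data can have any finite smoothness, and for $C^\infty$ data every subexponential rate is exceeded. Hence the polynomial upper bounds of the defocusing elliptic theory have no hyperbolic analogue, and the elementary exponential bound for bounded solutions is of the right order. The same growth occurs on every rectangular torus of dimension at least three.
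\end{abstract}

\section{Introduction}

The hyperbolic Nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{HNLS}
iu_t+u_{x_1x_1}-\alpha u_{x_2x_2}+2|u|^2u=0,\qquad x\in\TT^2=(\RR/2\pi\ZZ)^2,\quad \alpha>0,
\end{equation}
describes slow doubly periodic modulations of a wave train on deep water \cite{Zakharov}; see \cite{SW} for a survey. Both periods have been scaled to $2\pi$, so that $\sqrt\alpha$ is the aspect ratio of the torus. The sign of the cubic term plays no role: it is reversed by conjugating $u$, exchanging the axes and rescaling.

Equation (\ref{HNLS}) has the background solutions
\begin{equation}\label{background}
a\,e^{2ia^2t},\qquad a>0,
\end{equation}
and a mode $k\in\ZZ^2$ is unstable when $0<k_1^2-\alpha k_2^2<4a^2$. This region is unbounded. Martin and Yuen \cite{MY} found numerically that, for this reason, the recurrence familiar from one dimension is accompanied by a transfer of energy to higher and higher harmonics, which they called quasi-recurring energy leakage.

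The mathematical form of the question is due to Bourgain \cite{B96,B00}: can the Sobolev norms of a global periodic solution be unbounded, and how fast can they grow? Most results concern the defocusing elliptic cubic equation. On two-tori its norms grow at most polynomially \cite{B96,Staffilani,PTV}. Growth by an arbitrary finite factor was obtained in \cite{CKSTT,GK} and, on irrational tori, in \cite{GG}. Unbounded orbits were found for modified nonlinearities \cite{Hani} and on $\RR\times\TT^2$ \cite{HPTV}, and a recent preprint of Chen \cite{Chen1} constructs infinite cascades on the square torus. For the half-wave equation, which has no dispersion, exponentially growing solutions are constructed in \cite{Chen2}.

For (\ref{HNLS}) the literature deals mainly with well-posedness. The square torus is studied in \cite{Wang,ShenWang}, and global well-posedness for small mass was proved in \cite{LSW} when $\alpha$ is rational and $\sqrt\alpha$ is not. If $\sqrt\alpha$ is rational, there is a nonzero $k\in\ZZ^2$ with $k_1^2=\alpha k_2^2$, and the well-known solutions $f(k\cdot x)\exp(2it|f(k\cdot x)|^2)$ grow like $t^s$ in $H^s$ when $|f|$ is not constant. We know of no faster growth for (\ref{HNLS}) in the literature. In the other direction, Moser's product inequality and Gronwall's lemma give, for every solution with $|u|\le b$,
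\begin{equation}\label{upper}
\|u(t)\|_{H^s}\le \|u(0)\|_{H^s}\,e^{C_sb^2t},\qquad t\ge0 .
\end{equation}
We prove that, {\it whenever $\sqrt\alpha$ is irrational, the exponential order in (\ref{upper}) is attained.}

Our starting point is the description, by Grinevich and Santini \cite{GS,GS2}, of the anomalous waves (AWs) of the one-dimensional focusing NLS equation. Near the background each unstable mode is the sum of a growing and a decaying wave. These waves produce $O(1)$ effects however small they are, while the stable modes can be discarded. The time axis is then divided into intervals, in each of which only some modes are visible, and a single visible mode appears as an Akhmediev breather \cite{AEK}. In \cite{GS} the number of unstable modes is finite and the equation is integrable. Here there are infinitely many unstable modes and no spectral curve is available. We make the picture rigorous, for suitably prepared data, in three steps.

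\textbf{Step 1: Selection of the unstable modes.} Functions of $k\cdot x$ obey the one-dimensional equation, so every unstable mode $k$ carries an exact breather. Continued fractions provide modes with $|k|\to\infty$ whose growth rates exceed half of the maximal one. A seed of size $|k|^{-C}$ in such a mode becomes visible at a time of order $\log|k|$, and then has $H^s$ norm of order $|k|^s$.

\textbf{Step 2: Transmission of the invisible modes.} The earlier AWs leave decaying waves behind, and these must be carried through each later breather. Once the rapidly oscillating harmonics are removed, this is a scattering problem for a Zakharov--Shabat operator in the {\it time} variable. We show that the transmission coefficient is at least $c|k|^{-2}$ in modulus.

\textbf{Step 3: Construction from the future.} By Step 1, quadratic errors decay faster than any linear instability can amplify them. Integrating backwards from $t=+\infty$, we append one more breather to a given solution and leave its past almost unchanged. Infinitely many repetitions give the result.

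\begin{remark}
The matching of a breather with the growing and decaying waves comes from \cite{GS,GS2}. Backward integration from infinity is a standard method for multi-solitons \cite{Merle}, and the use of a decay rate that beats the linear instability appears in \cite{CLC}. The passage from repeated small perturbations within a fixed class of solutions to a single unbounded orbit follows the scheme of Hani \cite{Hani}. Lemma \ref{lem:jost} is a uniform version of Levinson's classical asymptotic theorem.
\end{remark}

Section \ref{sec:results} contains the statements. Section \ref{sec:modes} collects the properties of the background and of the breather, and selects the modes (Step 1). Section \ref{sec:trans} treats the transmission problem (Step 2), and Section \ref{sec:glue} the addition of one breather (Step 3). The theorems are proved in Section \ref{sec:final}.

\section{Results}\label{sec:results}

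The substitution $u(x,t)=ae^{2ia^2t}\psi(x,a^2t)$ turns (\ref{HNLS}) into
\begin{equation}\label{psi}
\psi_t=i(2-\cQ)\psi+G(\psi),\qquad G(\psi)=2i(|\psi|^2-2)\psi,
\end{equation}
where $\cQ$ is the Fourier multiplier with symbol
$$
Q(k)=a^{-2}(k_1^2-\alpha k_2^2).
$$
Every constant of modulus one solves (\ref{psi}). The statements involve the following objects.

\smallskip\noindent
1. The norms
$$
\|f\|_s=\sum_{\xi}(1+|\xi|)^s|\hat f(\xi)|,\qquad
\|f\|_{H^s}^2=\sum_{\xi}(1+|\xi|)^{2s}|\hat f(\xi)|^2,\qquad s\ge0,
$$
where $f=\sum_\xi\hat f(\xi)e^{i\xi\cdot x}$. The space $X^s$ defined by the first norm is a Banach algebra. It embeds in $H^s$ and, for integer $s$, in $C^s$.

\smallskip\noindent
2. For $0<q<4$, the angle $\phi(q)\in(0,\pi/2)$ and the growth rate $\sigma(q)\le2$:
$$
q=4\cos^2\phi,\qquad \sigma=2\sin2\phi=\sqrt{q(4-q)} .
$$
For an unstable mode $k$ we put $\phi_k=\phi(Q(k))$ and $\sigma_k=\sigma(Q(k))$.

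\smallskip\noindent
3. The Akhmediev breather \cite{AEK}, in the parametrization of \cite{GS}:
\begin{equation}\label{breather}
A_q(\theta,t)=\frac{\cosh(\sigma t+2i\phi)+\sin\phi\cos\theta}{\cosh(\sigma t)-\sin\phi\cos\theta}.
\end{equation}
It solves $iA_t+qA_{\theta\theta}+2(|A|^2-1)A=0$. Hence $A_{Q(k)}(k\cdot x,t)$ solves (\ref{psi}).

\smallskip\noindent
4. A finite, possibly empty, set $\cE\subset[1/2,2]$, independent of $\alpha$ and $a$. It is defined in Section \ref{sec:equal} by the zeros of an explicit integral.

\begin{definition}\label{def:adm}
The amplitude $a$ is {\rm admissible} if there are $\kappa\in[1/2,2]$ and an infinite set $\cK\subset\ZZ^2$ such that $Q(k)\to\kappa$ as $|k|\to\infty$ in $\cK$, and one of the following holds:

{\rm (I)} $Q(k)\ne\kappa$ for all $k\in\cK$;

{\rm (II)} $Q(k)=\kappa$ for all $k\in\cK$, and $\kappa\notin\cE$.
\end{definition}

\begin{proposition}\label{prop:adm}
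Let $\sqrt\alpha$ be irrational. If $\alpha\notin\QQ$, every $a$ with $a^2\ge\sqrt\alpha$ is admissible. If $\alpha\in\QQ$, the same is true outside a discrete set of amplitudes. For almost every $\alpha$, every $a>0$ is admissible.
\end{proposition}

\begin{theorem}\label{th:chain}
Let $a$ be admissible and $0<\delta\le1/16$. Let $2\le N_1\le N_2\le\dots$ be integers and $T_1,T_2,\dots$ arbitrary numbers. Then there are modes $k^{(j)}\in\cK$, $j\ge1$, whose appearance times
\begin{equation}\label{times}
t_j=8(N_j+5)\log|k^{(j)}|
\end{equation}
are positive and satisfy $t_j\ge T_j$ and $t_{j+1}\ge4t_j$, and there is a solution $\psi$ of (\ref{psi}), belonging to $C([0,\infty);X^{N_j})$ for every $j$, with the following properties. Put $\Phi_j=4\sum_{n<j}\phi_{k^{(n)}}$. Then $\|\psi(t)-1\|_{N_1}\le\delta$ for $0\le t\le t_1/2$. For $t_j/2\le t\le t_{j+1}/2$,
\begin{equation}\label{visible}
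\Big\|\psi(t)-e^{i\Phi_j+2i\phi_{k^{(j)}}}A_{Q(k^{(j)})}\big(k^{(j)}\cdot x,\,t-t_j\big)\Big\|_{N_j}\le2^{-j}\delta .
\end{equation}
At the ends of these intervals,
\begin{equation}\label{return}
\big\|\psi(t_j/2)-e^{i\Phi_j}\big\|_{N_j}\le 2^{1-j}\delta .
\end{equation}
\end{theorem}

Thus {\it exactly one mode is visible in each interval, the frequency of this mode tends to infinity, and the background is restored between the AWs with an error that tends to zero.} In the original variables we obtain the following.

\begin{theorem}\label{th:growth}
Let $a$ be admissible, $N\ge2$ an integer and $\epsilon>0$.

{\rm a)} There are a solution $u\in C([0,\infty);X^N)$ of (\ref{HNLS}) with $\|u(0)-a\|_N\le\epsilon$, and times $t'_j\to\infty$, such that
$$
\|u(t'_j)\|_{H^s}\ge\frac a4\exp\Big(\frac{s\,a^2t'_j}{8(N+5)}\Big),\qquad 0<s\le N .
$$

{\rm b)} Let $h$ be any real function with $h(t)/t\to0$ as $t\to\infty$. There are a $C^\infty$ solution of (\ref{HNLS}) on $\TT^2\times[0,\infty)$ with $\|u(0)-a\|_N\le\epsilon$, and times $t'_j\to\infty$, such that
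$$
e^{-h(t'_j)}\|u(t'_j)\|_{H^s}\to\infty\qquad\mbox{for every }s>0 .
$$

In both cases $|u|\le3a$ everywhere, and $\liminf_{t\to\infty}\min_{|c|=a}\|u(t)-c\|_N=0$.
\end{theorem}

By Proposition \ref{prop:adm}, this applies to every torus with irrational aspect ratio. On almost every torus the data can be taken arbitrarily small in $H^N$.

\begin{corollary}\label{cor:d}
Let $d\ge3$, and let $\alpha_1,\dots,\alpha_d$ be nonzero reals, not all of the same sign. For suitable $a$, the equation $iu_t+\sum_n\alpha_nu_{x_nx_n}+2|u|^2u=0$ on $\TT^d$ has solutions with all the properties listed in Theorem \ref{th:growth}. This includes the standard torus, $\alpha_n=\pm1$.
\end{corollary}

\begin{remark}
The data are specially prepared: every mode $k^{(j)}$ is seeded at $t=0$, and we make no claim about typical data. The growth takes place along a sequence of times, as it must for a recurrent solution. We do not decide whether a fixed exponential rate is possible for $C^\infty$ data. We also do not treat two-tori with rational aspect ratio, whose background has only finitely many unstable modes.
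\end{remark}

\section{The unstable modes and the Akhmediev breather}\label{sec:modes}

\subsection{The linear stage}

We write $G(b+z)=G(b)+G'(b)z+\Gamma(b;z)$, where
\begin{equation}\label{taylor}
\begin{array}{l}
G'(b)z=4i(|b|^2-1)z+2ib^2\bar z,\\[3pt]
\Gamma(b;z)=2i\big(2b|z|^2+\bar bz^2+|z|^2z\big).
\end{array}
\end{equation}
The group $e^{it(2-\cQ)}$ is isometric on $X^s$. If $c$ is a constant of modulus one, the real-linear operator $G'(c)$ has norm $2$ on every $X^s$. Equation (\ref{psi}) is locally well posed in each $X^s$. Since $\|G(\psi)\|_s\le C_s(1+\|\psi\|_0^2)\|\psi\|_s$, regularity persists, in both time directions, as long as $\|\psi\|_0$ stays bounded.

If $\ell$ is an unstable mode, the linearization of (\ref{psi}) at $c$ has the {\it decaying waves}
\begin{equation}\label{decaying}
c\,e^{-i\phi_\ell}e^{-\sigma_\ell t}\big(\beta e^{i\ell\cdot x}+\bar\beta e^{-i\ell\cdot x}\big),\qquad\beta\in\CC ,
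\end{equation}
as one checks using $2-Q(\ell)=-2\cos2\phi_\ell$.

\subsection{The breather}

Let $A=A_q$, $A_\pm=e^{\pm2i\phi}$ and $T=\sigma t$. Expanding (\ref{breather}) gives
\begin{equation}\label{tails}
A=A_\pm\big(1+\sigma e^{\mp i\phi}e^{-\sigma|t|}\cos\theta\big)+O(e^{-2\sigma|t|}),\qquad\pm t\ge0 .
\end{equation}
This expansion may be differentiated in $t$ and $\theta$, and is uniform for $q$ in compact subsets of $(0,4)$. For $t\to+\infty$ its first correction is a decaying wave.

Define $R>0$ and $\chi$ by $\cosh(T+i\phi)=Re^{i\chi}$, so that
\begin{equation}\label{Rchi}
\begin{array}{c}
R^2=\cosh^2T-\sin^2\phi,\\[3pt]
R\cos\chi=\cos\phi\cosh T,\qquad R\sin\chi=\sin\phi\sinh T .
\end{array}
\end{equation}
Then $A=-1+2\cos\phi\,Re^{i\chi}/\Delta$, with $\Delta=\cosh T-\sin\phi\cos\theta$. Let $\av{\cdot}$ denote the mean in $\theta$. From $\av{\Delta^{-1}}=R^{-1}$ and $\av{\Delta^{-2}}=R^{-3}\cosh T$ we get
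\begin{equation}\label{means}
\av{|A|^2}=1,\qquad V(t):=\av{A^2}=1+4i\cos\phi\,\sin\chi\,e^{2i\chi}.
\end{equation}
We shall also use
\begin{equation}\label{size}
|A|\le1+2\sin\phi,\qquad \av{A(\theta,0)e^{-i\theta}}=\frac{\sigma}{2(1+\cos\phi)}\ge\frac\sigma4 .
\end{equation}
For the first bound, note that $|A|^2$ is convex in $1/\Delta$ and equals $1\pm4\cos^2\phi\sin\phi/(\cosh T\mp\sin\phi)$ when $\cos\theta=\pm1$. The second formula follows from the Fourier series of the Poisson kernel.

\subsection{Unstable modes of high frequency}

\begin{proof}[Proof of Proposition \ref{prop:adm}]
Consider the infinitely many convergents $k_1/k_2>\sqrt\alpha$ of the continued fraction of $\sqrt\alpha$. They satisfy $0<k_1-k_2\sqrt\alpha<1/(bk_2)$, where $b\ge1$ is the next partial quotient. Hence
$$
0<k_1^2-\alpha k_2^2<\frac{2\sqrt\alpha}{b}+\frac1{k_2^2}.
$$
Pass to a subsequence on which these values converge to some $\kappa_0\in[0,2\sqrt\alpha]$.

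Suppose that $\kappa_0=0$, and let $a>0$ be arbitrary. Replace each $k$ by $nk$, where $n$ is the least positive integer with $n^2Q(k)>1$. Then $Q(nk)\to1$, and (I) holds with $\kappa=1$. For almost every $\alpha$ we can arrange $\kappa_0=0$, because the partial quotients of each parity are almost surely unbounded by the Borel--Bernstein theorem \cite{Khinchin}.

Suppose that $\kappa_0>0$ and $a^2\ge\sqrt\alpha$. Let $n\ge1$ be the largest integer with $\kappa:=n^2\kappa_0/a^2\le2$. Then $\kappa\ge1/2$, and we use the vectors $nk$. If $\alpha\notin\QQ$, their values $Q(nk)$ are distinct, and (I) holds after deleting at most one vector. If $\alpha\in\QQ$, the values lie in a discrete set, so they are eventually equal to $\kappa$. Then (II) holds unless $n^2\kappa_0/a^2\in\cE$, and this excludes only a discrete set of amplitudes.
\end{proof}

From now on an admissible $a$ is fixed, together with $\kappa$ and $\cK$, and we put
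$$
\rho=5/4 .
$$
Since $\sigma(\kappa)\ge\sqrt7/2>\rho$, after deleting finitely many modes we may assume that
\begin{equation}\label{rho}
0<Q(k)<4,\qquad\sigma_k>\rho\qquad\mbox{for all }k\in\cK .
\end{equation}
The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on the index of the norm and on the other fixed data. Unless we say otherwise, {\it they do not depend on $t$ or on the large mode $k$.}

\section{Transmission of a decaying wave through a breather}\label{sec:trans}

Let $k\in\cK$ be large. To obtain estimates uniform in $k$, we treat $\theta=k\cdot x$ as an independent variable. That is, we consider (\ref{psi}) for functions $\Psi(x,\theta,t)$ on $\TT^3$, where $\cQ$ now multiplies $e^{i\xi\cdot x+in\theta}$ by $Q(\xi+nk)$. The breather $A=A_{Q(k)}(\theta,t)$ solves this extended equation, and so does every solution on $\TT^2$. Conversely, the restriction to $\theta=k\cdot x$ sends solutions on $\TT^3$ to solutions on $\TT^2$. With the weight $(1+|\xi|+|n|)^s$ on $\TT^3$, it satisfies
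\begin{equation}\label{restrict}
\|\Psi(x,k\cdot x)\|_s\le|k|^s\|\Psi\|_s .
\end{equation}

Fix $\ell\in\cK$, and write $q=Q(\ell)$ and $\sigma=\sigma_\ell$ throughout this section. The function
\begin{equation}\label{sector}
v=e^{i\ell\cdot x}f(\theta,t)+e^{-i\ell\cdot x}\,\overline{g(\theta,t)}
\end{equation}
solves the linearization at $A$ if and only if $F=(f,g)^T$ solves
\begin{equation}\label{L}
\cL F:=iJF_t+MF-Q(\ell+kD)F=0 .
\end{equation}
Here $D=-i\partial_\theta$,
$$
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
M=\begin{pmatrix}4|A|^2-2&2A^2\\2\bar A^2&4|A|^2-2\end{pmatrix},
$$
and
$$
Q(\ell+kD)=q+\Omega D+Q(k)D^2,\qquad \Omega=2a^{-2}(\ell_1k_1-\alpha\ell_2k_2).
$$
We have the identity
$$
\Omega^2/4=Q(\ell)Q(k)+\alpha a^{-4}(\ell_1k_2-\ell_2k_1)^2 ,
$$
which shows that $|\ell_1k_2-\ell_2k_1|\lesssim|\Omega|$. The expressions $\Omega$ and $\ell_1k_2-\ell_2k_1$ are independent linear forms in $k$, because $Q(\ell)\ne0$. Therefore
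\begin{equation}\label{Omega}
|k|\lesssim|\Omega|\lesssim|k| .
\end{equation}

Let $M_\pm$ be the matrices $M$ with $A$ replaced by $A_\pm$. By (\ref{tails}) and (\ref{rho}), $M-M_\pm$ and its derivatives are $O(e^{-\rho|t|})$ for $\pm t\ge0$. Under (\ref{sector}), the decaying waves (\ref{decaying}) over $c=A_\pm$ correspond to $F=\beta e^{-\sigma t}e_\pm$, where
$$
e_\pm=\big(A_\pm e^{-i\phi_\ell},\ \bar A_\pm e^{i\phi_\ell}\big)^T .
$$

\subsection{The truncated problem}

The line $\ell+\ZZ k$ may meet the unstable region a second time, at $|n|$ of order $|k|$. We remove these remote modes by the projection $\Pi$ onto the harmonics $e^{in\theta}$ with $|n|\le|k|^{1/2}$, and study
\begin{equation}\label{trunc}
\Pi\cL F=0,\qquad F=\Pi F .
\end{equation}
By (\ref{Omega}), for large $k$,
\begin{equation}\label{stable}
|Q(\ell+nk)|\gtrsim|k|,\qquad1\le|n|\le|k|^{1/2}.
\end{equation}
So $n=0$ is the only unstable harmonic of (\ref{trunc}).

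\begin{lemma}\label{lem:jost}
For large $k\in\cK$, problem (\ref{trunc}) has a unique solution with $e^{\sigma t}F\to e_+$ as $t\to+\infty$. There is a number $\tau=\tau(\ell,k)$ such that, for all $s,p\ge0$,
\begin{align}
\|e^{\sigma t}F-e_+\|_s&\lesssim e^{-\rho t},&& t\ge0,\label{jost+}\\
\|e^{\sigma t}F-\tau e_-\|_s&\lesssim e^{t/4},&& t\le0,\label{jost-}\\
\|\cL F\|_s&\lesssim|k|^{-p}e^{-\rho|t|-\sigma t},&& t\in\RR.\label{defect}
\end{align}
\end{lemma}

\begin{proof}
Let $S_\pm(t)$ be the groups obtained by replacing $M$ with $M_\pm$ in (\ref{trunc}). On the $n$-th harmonic the generator is $iJ(M_\pm-Q(\ell+nk))$. For $n=0$ its eigenvalues are $\pm\sigma$. For $n\ne0$ the flow preserves the Hermitian form $M_\pm-Q(\ell+nk)$. The eigenvalues of $M_\pm$ are $0$ and $4$, so by (\ref{stable}) this form is definite, with condition number at most $2$. Hence, in operator norm on $X^s$,
$$
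\|S_\pm(t)\|\lesssim e^{\sigma|t|},\qquad e^{\sigma t}S_-(t)=P+O(e^{\sigma t})\quad(t\le0),
$$
where $P$ is a projection onto $\CC e_-$.

The functions $\|M-M_\pm\|_s$ are integrable on the respective half-lines. Gronwall's lemma on each half-line therefore gives $\|U(t,t')\|\lesssim e^{\sigma|t-t'|}$ for the propagator of (\ref{trunc}). In particular, a solution which is $o(e^{-\sigma t})$ at $+\infty$ vanishes, which proves uniqueness. Moreover, if $E=\Pi E$, the function $Z(t)=\int_t^\infty U(t,t')\,iJE(t')\,dt'$ solves $\Pi\cL Z=E$, and
\begin{equation}\label{duhamel}
\|Z(t)\|_s\lesssim e^{-\sigma t}\int_t^\infty e^{\sigma t'}\|E(t')\|_s\,dt' ,
\end{equation}
whenever the right-hand side is finite.

For $t\ge0$ take $E=e^{-\sigma t}\Pi(M-M_+)e_+$ and $F=e^{-\sigma t}e_+-Z$. This gives (\ref{jost+}). Continuing $F$ to negative times by $U$, we have $\|F\|_s\lesssim e^{-\sigma t}$ on $\RR$. For $t\le0$,
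$$
F(t)=S_-(t)F(0)+\int_t^0S_-(t-t')E_1(t')\,dt',\qquad E_1=-iJ\Pi(M-M_-)F ,
$$
and $e^{\sigma t'}\|E_1(t')\|_s\lesssim e^{\rho t'}$. Inserting the expansion of $S_-$, we obtain
$$
e^{\sigma t}F(t)=PF(0)+\int_{-\infty}^0e^{\sigma t'}PE_1(t')\,dt'+O\big((1+|t|)e^{\rho t}\big).
$$
This proves (\ref{jost-}). Finally, $\cL F=(1-\Pi)(M-M_\pm)F$, and $1-\Pi$ has norm at most $|k|^{-p}$ from $X^{s+2p}$ to $X^s$. This proves (\ref{defect}).
\end{proof}

We call $\tau$ the transmission coefficient. The rest of the section proves the following bound.

\begin{proposition}\label{prop:tau}
After deleting finitely many modes from $\cK$, for each fixed $\ell\in\cK$ we have $|\tau(\ell,k)|\gtrsim|k|^{-2}$ for all large $k\in\cK$.
\end{proposition}

\subsection{The Zakharov--Shabat limit}

Keeping only the harmonic $n=0$ in (\ref{L}), and using (\ref{means}), we arrive at the self-adjoint Zakharov--Shabat problem
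\begin{equation}\label{ZS}
\begin{pmatrix}i\partial_t+2&2V(t)\\2\overline{V(t)}&-i\partial_t+2\end{pmatrix}F=qF ,
\end{equation}
in which $q$ is the spectral parameter. The proof of (\ref{jost+}) and (\ref{jost-}) applies to (\ref{ZS}). It gives a solution $F^0(t)$ and a coefficient $\tau_0(q,Q(k))$.

To compare $F$ with $F^0$, put $E_0=\Pi(M-\av M)F^0=\Pi\cL F^0$. This function has zero mean in $\theta$, and both $E_0$ and $\partial_tE_0$ are $O(e^{-\rho|t|-\sigma t})$. Let $F^1=F^0+Q(\ell+kD)^{-1}E_0$. By (\ref{stable}),
$$
\Pi\cL F^1=\Pi(iJ\partial_t+M)\,Q(\ell+kD)^{-1}E_0=O\big(|k|^{-1}e^{-\rho|t|-\sigma t}\big).
$$
We remove this error by (\ref{duhamel}). By uniqueness the resulting solution is $F$. Thus
\begin{equation}\label{compare}
\begin{array}{l}
\|F-F^0\|_s\lesssim|k|^{-1}e^{-\sigma t}\quad(t\in\RR),\\[3pt]
\tau(\ell,k)=\tau_0(q,Q(k))+O(|k|^{-1}).
\end{array}
\end{equation}

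\begin{proof}[Proof of Proposition \ref{prop:tau} in case {\rm (I)}]
Let $F^u$ be the solution of (\ref{ZS}) with
$$
e^{-\sigma t}F^u\to e_u:=\big(A_-e^{i\phi_\ell},\ \bar A_-e^{-i\phi_\ell}\big)^T,\qquad t\to-\infty .
$$
The Wronskian $\det(F^0,F^u)$ is constant, and letting $t\to-\infty$ shows that it equals $-i\sigma\tau_0$. The functions $e^{\sigma t}F^0$ and $e^{-\sigma t}F^u$ solve Volterra equations on their half-lines. The kernels are $O(e^{-\rho|t'|})$, uniformly for complex $q$ near $\kappa$. Hence $\tau_0$ is analytic in its first argument and continuous in both, near $(\kappa,\kappa)$; continuity in the second argument holds in the same way for each $q\in(0,4)$.

If $q$ is real and $\tau_0(q,\kappa)=0$, then $F^0$ is proportional to $F^u$, so it is an $L^2$ eigenfunction of (\ref{ZS}). Eigenfunctions with different eigenvalues are orthogonal, so there are at most countably many such $q$. Therefore $\tau_0(\cdot,\kappa)$ is not identically zero, and it has no zeros in some punctured neighbourhood of $\kappa$.

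In case (I), $Q(\ell)$ lies in this punctured neighbourhood for all but finitely many $\ell\in\cK$, and we delete the exceptions. Then (\ref{compare}) gives $\tau(\ell,k)\to\tau_0(Q(\ell),\kappa)\ne0$ as $|k|\to\infty$.
\end{proof}

\subsection{Modes with equal growth rates}\label{sec:equal}

In case (II) we have $q=Q(k)=\kappa$ and $\phi_\ell=\phi_k=\phi$. Here $\tau_0$ vanishes, because (\ref{ZS}) has an explicit bound state. Indeed, differentiating (\ref{Rchi}) gives
$$
\chi_t=2\cos2\chi+2-\kappa,\qquad(\log R)_t=2\sin2\chi,
$$
$$
\big(\log(\cosh T+R)\big)_t=4\cos\phi\,\sin\chi .
$$
Together with (\ref{means}), these formulas show that
$$
y=\frac{2\cosh(T+i\phi)}{(\cosh T+R)^2}
$$
satisfies $y_t=i(2-\kappa)y+2iV\bar y$. So $Y_0=(y,\bar y)^T$ solves (\ref{ZS}). It is asymptotic to $e^{-\sigma t}e_+$ at $+\infty$ and to $e^{\sigma t}e_u$ at $-\infty$. In particular $F^0=Y_0$. We must therefore compute the first nonzero correction to $\tau$.

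Write $\cL=\cP-\Omega D$, where
$$
\cP=iJ\partial_t+M-\kappa-\kappa D^2
$$
does not depend on $k$ and preserves parity in $\theta$. The function $\cP Y_0=(M-\av M)Y_0$ is even in $\theta$ and has zero mean. With $D^{-1}$ acting on functions of zero mean, put
$$
Y_1=D^{-1}\cP Y_0,\qquad Y_2=D^{-1}\cP Y_1 .
$$
The second definition makes sense because $Y_1$ and $\cP Y_1$ are odd. Both $Y_1$ and $Y_2$ are $O(e^{-2\sigma|t|})$, together with their derivatives. Let $(Y,F)=\av{Y\cdot\bar F}$, and define
$$
I(\phi)=\int_\RR(\cP Y_1,Y_1)\,dT,\qquad
\cE=\{\kappa\in[1/2,2]:\ I(\phi(\kappa))=0\}.
$$

\begin{lemma}
The set $\cE$ is finite.
\end{lemma}

\begin{proof}
Use the variables $(T,\theta)$, so that $\partial_t=2\sin(2\phi)\,\partial_T$. The entries of $M$ and $Y_0$ extend holomorphically in $\phi$ to a neighbourhood of $[0,\pi/2)$ on which $|\sin\phi|<1$. (For $\bar A$ and $\bar y$, change the sign of $i$ in the explicit formulas.) Locally uniformly in $\phi$, the matrix $M$ is bounded and $Y_0=O(e^{-|T|})$, and the same holds for their derivatives. Hence $I$ is analytic on $[0,\pi/2)$.

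As $\phi\to0$ we have $A=1+2\phi(i\tanh T+\cos\theta/\cosh T)+O(\phi^2)$. Therefore
$$
M-\av M=\frac{\phi\cos\theta}{\cosh T}\begin{pmatrix}16&8\\8&16\end{pmatrix}+O(\phi^2),\qquad
Y_0=\frac1{2\cosh T}\begin{pmatrix}1\\1\end{pmatrix}+O(\phi e^{-|T|}),
$$
$$
Y_1=\frac{12i\phi\sin\theta}{\cosh^2T}\begin{pmatrix}1\\1\end{pmatrix}+O(\phi^2e^{-|T|}).
$$
At $\phi=0$ the time derivative drops out of $\cP$, all entries of $M$ equal $2$, and $\kappa=4$. So $\cP$ multiplies the leading term of $Y_1$ by $4-4-4=-4$. Consequently
$$
I(\phi)=-576\,\phi^2\int_\RR\frac{dT}{\cosh^4T}+O(\phi^3)=-768\,\phi^2+O(\phi^3).
$$
Thus $I\not\equiv0$, and its zeros in $(0,\pi/2)$ are isolated.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tau} in case {\rm (II)}]
Let $Y=Y_0+\Omega^{-1}Y_1+\Omega^{-2}Y_2$, so that $\cL Y=\Omega^{-2}\cP Y_2$. Since $M$ is Hermitian,
$$
\frac d{dt}(iJY,F)=(\cL Y,F)-(Y,\cL F).
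$$
The pairing $(iJY,F)$ tends to $0$ at $+\infty$. By (\ref{jost-}), at $-\infty$ it tends to $(iJe_u,\tau e_-)=-\sigma\bar\tau$. Integrate over $\RR$, and use (\ref{Omega}), (\ref{compare}), and (\ref{defect}) with $p=3$. This gives
$$
\sigma\bar\tau=\Omega^{-2}\int_\RR(\cP Y_2,Y_0)\,dt+O(|k|^{-3}).
$$
The operators $\cP$ and $D$ are symmetric, and $\cP Y_0=DY_1$, $DY_2=\cP Y_1$. Hence
$$
\int_\RR(\cP Y_2,Y_0)\,dt=\int_\RR(Y_2,DY_1)\,dt=\int_\RR(\cP Y_1,Y_1)\,dt=\frac{I(\phi)}\sigma .
$$
Since $\kappa\notin\cE$, this number is not zero, and (\ref{Omega}) gives $|\tau|\gtrsim|k|^{-2}$.
\end{proof}

\section{Adding one anomalous wave to a solution}\label{sec:glue}

We work with the set $\cK$ given by Proposition \ref{prop:tau}.

\begin{definition}
A smooth solution $\psi$ of (\ref{psi}) on $\TT^2\times[0,\infty)$ is {\rm returning}, with limit $c$, $|c|=1$, if
\begin{equation}\label{returning}
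\psi=c+w+r,\qquad
w=c\sum_{\ell\in S}e^{-i\phi_\ell}e^{-\sigma_\ell t}\big(\beta_\ell e^{i\ell\cdot x}+\bar\beta_\ell e^{-i\ell\cdot x}\big),
\end{equation}
where $S\subset\cK$ is finite and $\|r(t)\|_s\le C_se^{-2\rho t}$ for every $s$.
\end{definition}

\begin{proposition}\label{prop:glue}
Let $\psi$ be returning with limit $c$, and let $N\ge0$. For every sufficiently large $k\in\cK$ there is a returning solution $\tilde\psi$, with limit $ce^{4i\phi_k}$, such that, with $W=8(N+5)\log|k|$,
\begin{align}
\|\tilde\psi(t)-\psi(t)\|_N&\lesssim|k|^{-1},&&0\le t\le W/2,\label{past}\\
\|\tilde\psi(t)-ce^{2i\phi_k}A_{Q(k)}(k\cdot x,t-W)\|_N&\lesssim|k|^{-1},&&t\ge W/2 .\label{future}
\end{align}
\end{proposition}

Multiplying $\psi$ by a constant of modulus one changes neither the norms nor the numbers $\beta_\ell$. So in the proof we assume $c=A_-=e^{-2i\phi_k}$. We work on $\TT^3$ and for $t\ge0$, write $\|\cdot\|=\|\cdot\|_N$, and use the weights
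$$
m(t)=\min\big(1,e^{(t-W)/4}\big),\qquad\varpi(t)=e^{-2\rho t}m(t).
$$
Since $\rho=5/4$, they satisfy
\begin{equation}\label{weights}
\begin{array}{l}
\varpi(t)\le e^{-\rho t}m(t)\le|k|^{-2N-10}e^{-t},\\[3pt]
\varpi(t')\le\varpi(t)e^{-9(t'-t)/4}\quad\mbox{for }t'\ge t .
\end{array}
\end{equation}

\subsection{The approximate solution}

Let $B(\theta,t)=A_{Q(k)}(\theta,t-W)$. For $\ell\in S$ let $F_\ell$ be given by Lemma \ref{lem:jost}, and let $v_\ell$ correspond, by (\ref{sector}), to
$$
\frac{\beta_\ell\,e^{-\sigma_\ell W}}{\tau(\ell,k)}\,F_\ell(\theta,t-W).
$$
This normalization makes $v_\ell$ match the $\ell$-th wave of $w$ before the breather appears. Put $v=\sum_{\ell\in S}v_\ell$ and
$$
\Psi=B+v+r .
$$
By (\ref{tails}), (\ref{jost+}), (\ref{jost-}) and Proposition \ref{prop:tau},
\begin{equation}\label{pieces}
\|B-c\|\lesssim m,\qquad\|v-w\|\lesssim|k|^2e^{-\rho t}m,\qquad\|w\|+\|r\|\lesssim e^{-\rho t}.
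\end{equation}

The functions $B$, $c$ and $\psi$ solve the equation, and $w$ solves its linearization at $c$. Hence the residual $\cR=\Psi_t-i(2-\cQ)\Psi-G(\Psi)$ equals
$$
\cR=E+\big(G'(c)-G'(B)\big)r+\Gamma(c;w+r)-\Gamma(B;v+r),
$$
where $E=v_t-i(2-\cQ)v-G'(B)v$ is the truncation error. By (\ref{defect}),
$$
\|E\|\lesssim|k|^{2-p}e^{-\rho t-\rho|t-W|}\le|k|^{2-p}e^{\rho W}\varpi(t).
$$
The last step is an equality for $t\ge W$; for $t\le W$ it holds because $\varpi$ decreases. We take $p=10(N+5)$, so that $|k|^{p}=e^{\rho W}$. By (\ref{taylor}), the other terms of $\cR$ are bounded by a constant times
$$
\|B-c\|\big(\|r\|+\|w+r\|^2\big)+\big(\|w+r\|+\|v-w\|\big)\|v-w\| .
$$
Using (\ref{pieces}), we conclude that
\begin{equation}\label{residual}
\|\cR(t)\|\lesssim|k|^4\varpi(t).
\end{equation}

\subsection{The exact solution}

By (\ref{tails}), (\ref{weights}) and (\ref{pieces}), we have $\|\Psi-A_\pm\|\lesssim e^{-t}+e^{-\rho|t-W|}$ for $\pm(t-W)\ge0$. Therefore, in operator norm,
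$$
\|G'(\Psi(t))\|\le2+C\big(e^{-t}+e^{-\rho|t-W|}\big).
$$
The integral of the last term is bounded independently of $k$. So the propagator $\mathcal U$ of $z_t=i(2-\cQ)z+G'(\Psi)z$ satisfies $\|\mathcal U(t,t')\|\lesssim e^{2(t'-t)}$ for $t'\ge t\ge0$.

The function $\Psi+z$ is an exact solution if
\begin{equation}\label{fixed}
z(t)=\int_t^\infty\mathcal U(t,t')\big[\cR-\Gamma(\Psi;z)\big](t')\,dt' .
\end{equation}
By (\ref{weights}),
$$
\int_t^\infty e^{2(t'-t)}\varpi(t')\,dt'\le4\varpi(t),\qquad\sup_{t\ge0}|k|^4\varpi(t)\le|k|^{-6}.
$$
Consider continuous functions with the norm $\sup_t\|z(t)\|/\varpi(t)$, and the ball of radius $C'|k|^4$. On this ball the Lipschitz constant of $z\mapsto\Gamma(\Psi;z)$ is $O(C'|k|^{-6})$. In view of (\ref{residual}), the right-hand side of (\ref{fixed}) is a contraction of the ball, if we fix $C'$ large and then take $k$ large. We obtain a solution with
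\begin{equation}\label{z}
\|z(t)\|\lesssim|k|^4\varpi(t),
\end{equation}
and we define $\tilde\psi(x,t)=(\Psi+z)(x,k\cdot x,t)$.

For $t\le W/2$ we have
$$
\Psi+z-\psi=(B-c)+(v-w)+z=O\big(|k|^4e^{-W/8}\big),
$$
and for $t\ge W/2$ we have
$$
\Psi+z-B=v+r+z=O\big(|k|^4e^{-\rho W/2}\big).
$$
Since $e^{-W/8}=|k|^{-N-5}$, estimates (\ref{past}) and (\ref{future}) follow from (\ref{restrict}).

It remains to check that $\tilde\psi$ is returning. Now $k$ is fixed, and constants may depend on it. For any $s$, the bounds above give $\|\cR\|_s=O(e^{-2\rho t})$ and $\|\mathcal U(t,t')\|=O(e^{2(t'-t)})$ on $X^s$. So (\ref{fixed}) has a solution which is $O(e^{-2\rho t})$ in $X^s$ on a sufficiently remote half-line. The same contraction estimate in $X^0$ shows that it coincides with $z$ for large $t$. Persistence of regularity then gives $\|z(t)\|_s\le C_se^{-2\rho t}$ for all $t\ge0$.

By (\ref{tails}), up to $O(e^{-2\rho t})$, the function $B$ equals $A_+$ plus a decaying wave of the mode $k$. By (\ref{jost+}), up to $O(e^{-2\rho t})$, each $v_\ell$ is the decaying wave of the mode $\ell$ over $A_+$ with coefficient $\beta_\ell/\tau(\ell,k)$. Hence $\tilde\psi$ has the form (\ref{returning}), with the set $S\cup\{k\}$ and the limit $A_+=ce^{4i\phi_k}$. Proposition \ref{prop:glue} is proved. \qed

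\section{The infinite sequence of anomalous waves and the growth of the norms}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{th:chain}]
The constant $\psi_0\equiv1$ is returning. Suppose that $\psi_{j-1}$ is returning with limit $e^{i\Phi_j}$. Apply Proposition \ref{prop:glue} with $N=N_j$, and call the new solution $\psi_j$, the new mode $k^{(j)}$, and $t_j=W$. The limit of $\psi_j$ is $e^{i\Phi_{j+1}}$. We take $k^{(j)}$ so large that:

i) the left-hand sides of (\ref{past}) and (\ref{future}) are at most $2^{-j-1}\delta$;

ii) $t_j\ge\max(1,T_j,4t_{j-1})$, where $t_0=0$;

iii) $\|\psi_{j-1}(t_j/2)-e^{i\Phi_j}\|_{N_j}\le2^{-j}\delta$.

By i) and ii), the sequence $\psi_n$ converges in $X^{N_j}$, for each $j$, uniformly on bounded time intervals. Passing to the limit in the Duhamel formula, we see that the limit $\psi$ solves (\ref{psi}) on $[0,\infty)$. Summing (\ref{past}) gives
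$$
\|\psi(t)-\psi_j(t)\|_{N_{j+1}}\le2^{-j-1}\delta,\qquad0\le t\le t_{j+1}/2,\quad j\ge0 .
$$
For $j=0$ this is the estimate on the first interval. Together with (\ref{future}) it gives (\ref{visible}). Applied with $j-1$ in place of $j$, and combined with iii), it gives (\ref{return}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:growth}]
Apply Theorem \ref{th:chain} with $\delta=\min(1/16,\epsilon/a)$ and $N_1\ge N$. Put $u(x,t)=ae^{2ia^2t}\psi(x,a^2t)$ and $t'_j=t_j/a^2$. The estimate of the initial datum and the recurrence follow at once.

Since $\sigma_k>5/4$, we have $\cos\phi_k>5/16$, and hence $1+2\sin\phi_k<2.9$. By (\ref{size}) and (\ref{visible}), $|u|\le3a$. The same two formulas show that the Fourier coefficient of $\psi(t_j)$ at $k^{(j)}$ has modulus at least $5/16-\delta\ge1/4$. Therefore, by (\ref{times}),
\begin{equation}\label{lower}
\|u(t'_j)\|_{H^s}\ge\frac a4|k^{(j)}|^s=\frac a4\exp\Big(\frac{s\,a^2t'_j}{8(N_j+5)}\Big).
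\end{equation}

Part a) is the choice $N_j=N$. For part b) take $N_j=N+j$, so that the solution is $C^\infty$. Since $h(t)=o(t)$, we can choose $T_j$ such that
$$
\frac{t}{8(N_j+5)}\ge j\big(1+|h(t/a^2)|\big)\qquad\mbox{for }t\ge T_j .
$$
Then the exponent in (\ref{lower}) is at least $sj(1+|h(t'_j)|)$, and b) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:d}]
Order the variables so that $\alpha_1$ and $\alpha_2$ have one sign and $\alpha_3$ has the other. For integers $(p_1,p_2)\ne(0,0)$, functions of $p_1x_1+p_2x_2$ and $x_3$ obey a two-dimensional hyperbolic equation. The modulus of the ratio of its coefficients is
$$
\lambda=\Big|\frac{\alpha_1}{\alpha_3}\Big|p_1^2+\Big|\frac{\alpha_2}{\alpha_3}\Big|p_2^2 .
$$
If one of the numbers $r_n=|\alpha_n/\alpha_3|^{1/2}$, $n=1,2$, is irrational, take $(p_1,p_2)=(1,0)$ or $(0,1)$ accordingly. Otherwise choose positive $p_1,p_2$ with $p_1r_1=p_2r_2$, so that $\lambda=2(p_1r_1)^2$. In both cases $\sqrt\lambda$ is irrational.

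Rescaling time and amplitude brings the reduced equation to the form (\ref{HNLS}) with $\alpha=\lambda^{\pm1}$, and leaves the product $a^2t$ unchanged. A frequency $(\xi_1,\xi_2)$ of the reduced problem becomes $(p_1\xi_1,p_2\xi_1,\xi_2,0,\dots,0)$. So the norms of the lifted solution are at least those of the two-dimensional one, and at most a constant multiple of them. Proposition \ref{prop:adm} and Theorem \ref{th:growth} complete the proof.
\end{proof}

\end{document}
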